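# Global motion of an undamped elastic body in a viscous incompressible fluid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the three-dimensional free-interface problem coupling the Navier–Stokes equations to the Lamé system, with no damping in the solid or on the interface. For a body attached to a rigid wall, we prove global existence and uniqueness for small smooth data in arbitrary smooth geometry. For a freely floating body of natural volume, which is the problem of Coutand and Shkoller, we prove the same for every smooth shape and almost every Poisson ratio. The fluid comes to rest, the floating body converges to a translate of its reference shape, and its interior motion converges to a single pressure wave.

## 1. Introduction

### 1.1 The problem

Let $\Omega\subset\mathbb R^3$ be a bounded smooth domain. A smooth closed surface $\Gamma\subset\Omega$ divides it into connected open sets $S$ (solid) and $F$ (fluid). Let $n$ be the outer normal of $S$. Put $\Gamma_F=\partial F\cap\partial\Omega$ and $\Gamma_S=\partial S\cap\partial\Omega$, and assume $\Gamma_F\ne\emptyset$. The body is *free* if $\Gamma_S=\emptyset$, and *attached* otherwise.

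The unknowns are the displacement $\xi$ on $S$, and the velocity $u$ and pressure $P$ on $F(t)=\Omega\setminus(\mathrm{id}+\xi(t))(\overline S)$. With $D=\operatorname{sym}\nabla$, they satisfy

$$
\begin{aligned}
&u_t+u\cdot\nabla u=\operatorname{div}\mathbb T,\quad \operatorname{div}u=0,\quad \mathbb T=2\nu Du-PI &&\text{in }F(t),\\
&\xi_{tt}=\operatorname{div}\Sigma(\xi),\quad \Sigma(\xi)=2\mu D\xi+\lambda(\operatorname{div}\xi)I&&\text{in }S,\\
&u\circ(\mathrm{id}+\xi)=\xi_t,\quad (\mathbb T\circ(\mathrm{id}+\xi))\operatorname{Cof}(I+\nabla\xi)n=\Sigma(\xi)n&&\text{on }\Gamma,
\end{aligned}\tag{1}
$$

with $u=0$ on $\Gamma_F$ and $\xi=0$ on $\Gamma_S$. We assume $\nu>0$, $\mu>0$ and $\beta:=\lambda+2\mu/3>0$.

### 1.2 Previous results

- **Local existence** is due to Coutand and Shkoller [CS]; see also [KT, RV, BGT].
- **With damping**, global small solutions were obtained by Ignatova, Kukavica, Lasiecka and Tuffaha [IKLT] for the equation $\xi_{tt}-\Delta\xi+c_1\xi_t+c_2\xi=0$. Kukavica and Ożański [KO] removed the last term in flat geometry. In 2026, Ingimarson, Kukavica and Ożański [IKO] treated a curved, attached, damped body by adding a vacuum bubble that controls the mean pressure. They note that general domains remain open without the bubble.
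- **Without damping**, the only global moving-interface result I know is Coutand's [C]. It concerns the wave equation in a flat periodic layer attached to a wall, and gives convergence to flat-interface solutions.
- **With the interface frozen**, Disser and Luckas [DL] proved global existence for a free undamped Lamé body of any shape, and convergence to pressure waves modulo rigid motions. This extends the linear theory of Avalos and Triggiani [AT]. They record that global existence for (1) is unknown, even for small data.

### 1.3 Formulation

We write $\|\cdot\|_{s,F}$, $\|\cdot\|_{s,S}$ and $|\cdot|_s$ for the $H^s$ norms on $F$, $S$ and $\Gamma$. Put $V=H^1_0(\Omega)^3$ and $f^{(j)}=\partial_t^jf$.

Let $Eh$ be the harmonic extension to $F$ of the trace $h|_\Gamma$, with zero data on $\Gamma_F$. For small $\xi$, the map $\Phi=\mathrm{id}+E\xi$ is a diffeomorphism of $F$ onto $F(t)$. Set $v=u\circ\Phi$ and $p=P\circ\Phi$ in $F$, and $v=\xi_t$ in $S$. With $G=\nabla E\xi$ and $J=\det(I+G)$, define

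$$
\begin{aligned}
m(v,\varphi)&=\int_FJv\cdot\varphi+\int_Sv\cdot\varphi,\qquad k(\xi,\varphi)=\int_S\Sigma(\xi):\nabla\varphi,\\
\mathfrak a(v,\varphi)&=2\nu\int_FJ\operatorname{sym}\big(\nabla v(I+G)^{-1}\big):\operatorname{sym}\big(\nabla\varphi(I+G)^{-1}\big),\\
B\varphi&=\operatorname{Cof}(I+G):\nabla\varphi|_F,\qquad N(G,v)=\nabla v\operatorname{Cof}(I+G)^{\top}(v-Ev).
\end{aligned}
$$

Then (1) becomes the following problem for $v(t)\in V$:

$$
\begin{gathered}
m(v',\varphi)+\mathfrak a(v,\varphi)+k(\xi,\varphi)-(p,B\varphi)_F+(N,\varphi)_F=0\quad(\varphi\in V),\\
Bv=0,\qquad \xi'=v|_S .
\end{gathered}\tag{2}
$$

Write $p=c+\pi$, where $c(t)$ is the mean of $p$ over $F$. For a free body, put the origin at the barycentre of $\Gamma$ and set

$$
b=\frac1{|\Gamma|}\int_\Gamma\xi,\qquad w=\frac1{2|S|}\int_S\operatorname{curl}\xi,\qquad r=b+w\times x .
$$

We identify $r$ with $(b,w)\in\mathbb R^6$. For an attached body, set $r=0$. In both cases put $a=\xi-r$ and $\alpha=a|_\Gamma$. Since $r$ depends only on $\xi|_\Gamma$, the Korn and trace inequalities give

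$$
\|a\|_{1,S}^2\lesssim k(\xi,\xi),\qquad |r^{(j+1)}|+|\alpha^{(j+1)}|_{1/2}\lesssim\|v^{(j)}\|_{1,F}.\tag{3}
$$

Fix an integer $K\ge3$. Solutions are measured by

$$
\begin{aligned}
X_T={}&\operatorname*{ess\,sup}_{0<t<T}\Big[\sum_{j\le K-2}\big(\|a^{(j)}\|_{3,S}+\|v^{(j)}\|_{3,F}+\|p^{(j)}\|_{2,F}\big)+\sum_{j<K}\|v^{(j)}\|_V\\
&\qquad\qquad+\|p^{(K-1)}\|_{0,F}+\|v^{(K)}\|_{L^2(\Omega)}\Big]+\|v\|_{H^K(0,T;H^1(F))}.
\end{aligned}
$$

A *solution* has $X_T<\infty$ and $\inf J>0$ on compact time intervals. It therefore satisfies (1) in the strong sense.

We call $(\xi_0,v_0)$ *compatible data of size $\varepsilon$* if there are $v_1,\dots,v_K$ and $p_0,\dots,p_{K-1}$ with two properties. First, (2) and its first $K-1$ formal time derivatives hold at $t=0$ with $\xi=\xi_0$, $v^{(j)}=v_j$ and $p^{(j)}=p_j$, where $\xi_0|_{\Gamma_S}=0$. Second,

$$
\|\xi_0\|_{3,S}+\sum_{j\le K-2}\|v_j\|_{3,F}+\sum_{j<K}\big(\|v_j\|_V+\|p_j\|_{0,F}\big)+\|v_K\|_{L^2(\Omega)}\le\varepsilon .
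$$

These are the usual compatibility conditions. They hold, for example, for small $\xi_0,v_0\in C_c^\infty(S)^3$ with the fluid at rest.

The body has *natural volume* if $\int_S\det(I+\nabla\xi_0)=|S|$. This is automatic when $\xi_0=0$, as in [CS, BGT].

### 1.4 Results

A *pressure mode* is a nonzero $\phi\in H^1_0(S)^3$ such that $-\operatorname{div}\Sigma(\phi)=\omega^2\phi$ and $\Sigma(\phi)n=sn$ on $\Gamma$, with $s$ constant. A *pressure wave* is a series $\sum_j(A_j\cos\omega_jt+B_j\sin\omega_jt)\phi_j$ of such modes that converges in the energy norm. Balls carry nonzero pressure waves, so the solid need not come to rest.

Let $c_P=\sqrt{\lambda+2\mu}$, $c_S=\sqrt\mu$ and $\vartheta=c_P/c_S$. The number $\vartheta$ is a smooth reparametrization of the Poisson ratio. Put

$$
\widehat{1_S}(\zeta)=\int_Se^{-i\zeta\cdot x}dx,\qquad \Psi(\kappa)=\Big(\int_{\mathbb S^2}|\widehat{1_S}(\kappa\theta)|^2d\theta\Big)^{1/2}.
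$$

For a free body we use the non-resonance condition

$$
\Psi(\kappa)+\Psi(\vartheta\kappa)\gtrsim(1+\kappa)^{-\gamma}\qquad(\kappa\ge0).\tag{NR}
$$

**Theorem 1.** *Assume one of the following.*

- *(A) The body is attached, and $K\ge3$.*
- *(B) The body is free and has natural volume, (NR) holds, and $K\ge\max(3,2\gamma+1)$.*

*There are $\varepsilon_0,C>0$ such that, for compatible data of size $\varepsilon\le\varepsilon_0$, problem (1) has a unique global solution. It satisfies*

$$
X_\infty+\sup_{t\ge0}|r(t)|\le C\varepsilon,\qquad \lim_{t\to\infty}\|v(t)\|_{2,F}=0 .
$$

*If the body has natural volume, there are a pressure wave $\xi_*$ and a vector $b_\infty$, which is zero in case (A), such that*

$$
\|\xi(t)-b_\infty-\xi_*(t)\|_{1,S}+\|\xi'(t)-\xi_*'(t)\|_{0,S}\to0 .\tag{4}
$$

*In case (B), $\xi_*=0$ if $\Psi$ has no zeros.*

**Proposition 2.** *Let the body be free.*

1. *For every smooth $S$ there is $\gamma$ such that (NR) holds for almost every $\vartheta>1$.*
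2. *Suppose some line is normal to $\Gamma$ at exactly one point, and the Gauss curvature is nonzero there. Then (NR) holds with $\gamma=2$ for all but finitely many $\vartheta$. If also $\Psi$ has no zeros, it holds for every $\vartheta$.*

Absence of zeros of $\Psi$ is the Pompeiu property of $S$. It holds whenever $\Gamma$ is not real-analytic [W]. It also holds for non-spherical ellipsoids, because the Fourier transform of a ball vanishes only at isolated radii. Thus Theorem 1 covers these ellipsoids for all Lamé constants, and balls for almost all.

For a free body that violates (NR) or does not have natural volume, I do not prove global existence. In those cases Proposition 5 gives a lifespan $\gtrsim\varepsilon^{-2}$.

### 1.5 Method

The starting point is an idea of Brandt, Mîndrilă and Roy [BMR], who construct periodic solutions for a multilayered structure with Kelvin–Voigt damping. They decouple the system by stationary Stokes and Lamé liftings. This exposes a stable relaxation that does not smooth, and a lower-order remainder that is handled by the energy identity.

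The same decoupling works for an undamped solid, because fluid viscosity and solid elasticity together act as a Kelvin–Voigt element *on the interface*. This gives spatial regularity uniformly in time (§2), without any decay in the solid. The energy estimates then close using only time derivatives (§3). As in [C], the fluid domain is parametrized by an extension of the interface displacement. The remaining difficulty is the drift of a free body, since dissipation gives only $r'\in L^2(0,\infty)$. It is resolved in §5.

Implicit constants never depend on $T$ or $\varepsilon$.

## 2. Relaxation at the interface

We use two standard facts.

First, $\operatorname{div}$ has bounded right inverses $L^2_0(F)\to H^1_0(F)^3$ and $\mathcal B:L^2(F)\to V$. For the second, extend the datum by a constant on $S$ so that it has mean zero on $\Omega$.

Second, consider the Dirichlet problem for $1-\operatorname{div}\Sigma$ in $S$, and the Stokes problem in $F$ with Dirichlet data on $\Gamma_F$ and Dirichlet or traction data on $\Gamma$. Both have full elliptic regularity [ADN]. For $l\ge1$, force in $H^{l-1}$, divergence in $H^l$, Dirichlet data in $H^{l+1/2}$ and traction in $H^{l-1/2}$ give a solution in $H^{l+1}$, with pressure in $H^l$.

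If $\|G\|_{2,F}\le\delta_0$ with $\delta_0$ small, then $m$ is coercive on $L^2(\Omega)^3$, and

$$
\mathfrak a(\varphi,\varphi)\gtrsim\|\varphi\|_{1,F}^2\quad(\varphi\in V),\qquad \|B\mathcal B-I\|_{L^2\to L^2}\le\tfrac12 .\tag{5}
$$

For $l\in\{0,2\}$, let $\mathcal X_l$ consist of the triples $(d,u,q)\in H^{l+1}(S)^3\times H^{l+1}(F)^3\times H^l(F)$ with $d|_{\Gamma_S}=0$ and $u|_{\Gamma_F}=0$. Let $\mathcal Y_0=V'$. Let $\mathcal Y_2$, with the quotient norm, consist of the functionals

$$
\varphi\mapsto(f_1,\varphi)_S+(f_2,\varphi)_F+(f_3,\nabla\varphi)_F,\qquad f_1,f_2\in H^1,\quad f_3\in H^2 .
$$

**Lemma 3.** *Let $\sup_t\|G\|_{2,F}\le\delta_0$ with $\delta_0$ small, and let $l\in\{0,2\}$. Take $h_0\in H^{l+1/2}(\Gamma)^3$ and*

$$
(\ell,g,f)\in L^\infty\big(0,T;\mathcal Y_l\times H^l(F)\times H^{l+1/2}(\Gamma)^3\big).
$$

*Then the problem*

$$
\begin{gathered}
\mathfrak a(u,\varphi)-(q,B\varphi)_F+k(d,\varphi)+(d,\varphi)_S=\ell(\varphi)\quad(\varphi\in V),\\
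Bu+\int_Fq=g,\qquad d(t)|_\Gamma=h_0+\int_0^t(u|_\Gamma+f)
\end{gathered}
$$

*has a unique solution in $L^\infty(0,T;\mathcal X_l)$. The solution operator is bounded independently of $T$.*

*Proof.* Replacing $G$ by $0$ changes the first two equations by an operator $\mathcal X_l\to\mathcal Y_l\times H^l$ of norm $O(\delta_0)$. By a Neumann series, it suffices to treat $G=0$.

Fix $h=d|_\Gamma$. Test functions in $H^1_0(S)^3$ determine $d$ by a Dirichlet problem. What remains is a Stokes traction problem for $(u,q)$. It is uniquely solvable, because eliminating $u$ gives a coercive equation for $q$. Elliptic regularity yields

$$
\|(d,u,q)\|_{\mathcal X_l}\lesssim|h|_{l+1/2}+\|\ell\|_{\mathcal Y_l}+\|g\|_{l,F}.
$$

The problem thus reduces to an ordinary differential equation

$$
h'+Lh=\tilde f,\qquad h(0)=h_0 .\tag{6}
$$

Here $\tilde f$ is bounded in $L^\infty H^{l+1/2}$ by the data, and $L$ is bounded on $H^{i+1/2}(\Gamma)^3$ for every integer $i\ge0$.

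We have $L=\mathcal K\Lambda$, where $\Lambda:H^{1/2}\to H^{-1/2}$ is the symmetric coercive Dirichlet-to-Neumann map of $1-\operatorname{div}\Sigma$. The map $\mathcal K$ sends $\tau$ to $u|_\Gamma$, where

$$
\mathfrak a(u,\varphi)-(q,\operatorname{div}\varphi)_F=\langle\tau,\varphi\rangle_\Gamma,\qquad \operatorname{div}u=-\int_Fq .
$$

Test functions in $H^1_0(F)^3$ bound the mean-free part of $q$ by $\|u\|_{1,F}$. Hence

$$
\langle\tau,\mathcal K\tau\rangle=\mathfrak a(u,u)+\Big(\int_Fq\Big)^2\gtrsim\|u\|_{1,F}^2+\|q\|_{0,F}^2\gtrsim|\tau|_{-1/2}^2 .
$$

When $\tilde f=0$, it follows that

$$
\frac d{dt}\langle\Lambda h,h\rangle=-2\langle\Lambda h,\mathcal K\Lambda h\rangle\le-C^{-1}\langle\Lambda h,h\rangle .
$$

So $e^{-tL}$ decays exponentially on $H^{1/2}$. This proves the case $l=0$.

For $l=2$, choose finitely many vector fields $Z_i\in C_c^\infty(\Omega)^3$ that are tangent to $\Gamma$ and span its tangent spaces. Conjugate $L$ by composition with $\exp(s_1Z_i)\circ\exp(s_2Z_j)$. After a change of variables, the conjugated operator is defined by a variational problem on $\mathcal X_0$ whose coefficients are smooth in $(s_1,s_2,x)$. It therefore depends smoothly on $(s_1,s_2)$ in the operator norm of $H^{1/2}$. Differentiation at zero shows that $[Z_i,L]$ and $[Z_i,[Z_j,L]]$ are bounded on $H^{1/2}$. Also

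$$
[Z_iZ_j,L]=[Z_i,[Z_j,L]]+[Z_j,L]Z_i+[Z_i,L]Z_j .
$$

Apply $Z_i$, and then $Z_iZ_j$, to (6). The new right-hand sides are bounded in $H^{1/2}$ by $|\tilde f|_{3/2}+|h|_{1/2}$ and by $|\tilde f|_{5/2}+|h|_{3/2}$, respectively. Two applications of the $H^{1/2}$ estimate bound $h$ in $L^\infty H^{5/2}$. ∎

## 3. A linear estimate uniform in time

Let $T<\infty$ and $\bar v\in C^\infty([0,T];H^3(F)^3)$. The *linear problem* is (2), with the given initial data and with

$$
G=\nabla E\Big(\xi_0+\int_0^t\bar v\Big),\qquad N=N(G,\bar v).
$$

Mixed norms in this section are over $(0,T)\times F$. Set

$$
\eta=\sum_{j\le K-2}\|\bar v^{(j)}\|_{L^\infty H^3}+\sum_{j<K}\|\bar v^{(j)}\|_{L^2H^1\cap L^\infty H^1}+\|\bar v^{(K)}\|_{L^2H^1+L^1H^1}.
$$

**Proposition 4.** *Suppose that $\bar v=\sum_{j\le K-2}t^jv_j/j!$ near $t=0$, that $\sup_t\|G\|_{2,F}\le\delta_0$, and that $\eta\le\sqrt\varepsilon$. For small $\varepsilon$, the linear problem has a unique solution, and $X_T\le C_0\varepsilon$. The constant $C_0$ and the smallness threshold are independent of $T$ and $\bar v$.*

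*Proof.* **Step 1: identities.** Differentiating $j$ times gives

$$
\begin{gathered}
m(v^{(j+1)},\varphi)+\mathfrak a(v^{(j)},\varphi)+k(\xi^{(j)},\varphi)-(p^{(j)},B\varphi)=-R_j(\varphi),\\
Bv^{(j)}=g_j,
\end{gathered}\tag{7}
$$

where $g_j=-\sum_{i=1}^j\binom jiB^{(i)}v^{(j-i)}$ and

$$
R_j(\varphi)=(N^{(j)},\varphi)+\sum_{i=1}^j\binom ji\Big[m^{(i)}(v^{(j-i+1)},\varphi)+\mathfrak a^{(i)}(v^{(j-i)},\varphi)-(p^{(j-i)},B^{(i)}\varphi)\Big].
$$

All integrals in $R_j$ are over $F$. Put

$$
e_j=\tfrac12m(v^{(j)},v^{(j)})+\tfrac12k(\xi^{(j)},\xi^{(j)}),\qquad e=\sum_{j\le K}e_j,\qquad \mathcal D=\sum_{j\le K}\|v^{(j)}\|_{1,F}^2 .
$$

For solutions that are smooth in time,

$$
e_j'+\mathfrak a(v^{(j)},v^{(j)})=\tfrac12m'(v^{(j)},v^{(j)})-R_j(v^{(j)})+(p^{(j)},g_j).\tag{8}
$$

For $j=K$, we always read the last term as $(p^{(K-1)},g_K)'-(p^{(K-1)},g_K')$.

**Step 2: existence.** Choose increasing finite-dimensional spaces $V_n\subset V$ and $Q_n\subset L^2(F)$ with dense unions. Require that $v_j\in V_n$ and $p_j\in Q_n$ for $j<K$, and that $\mathcal BQ_n\subset V_n$. Seek $(v,p)\in V_n\times Q_n$, with $\xi=\xi_0+\int_0^tv$, testing the equation on $V_n$ and the constraint on $Q_n$.

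By (5), the inf-sup condition holds uniformly in $n$. The equation and the differentiated constraint thus form a nonsingular system for $(v',p)$. This is a linear ordinary differential equation, with a smooth solution.

By induction, compatibility gives $v^{(j)}(0)=v_j$ for $j<K$ and $p^{(j)}(0)=p_j$ for $j<K-1$. The value $N^{(K-1)}(0)$ differs from its formal nonlinear value by $O(\varepsilon^2)$ in $L^2$. Therefore

$$
|m(v^{(K)}(0)-v_K,\varphi)|\lesssim\varepsilon^2\|\varphi\|_{L^2}\quad\text{if }\varphi\in V_n,\ B(0)\varphi\perp Q_n .
$$

Choose $\varphi_0\in V_n$ with $B(0)\varphi_0-g_K(0)\perp Q_n$ and $\|\varphi_0\|_V\lesssim\varepsilon$. Taking $\varphi=v^{(K)}(0)-\varphi_0$ gives $e(0)\lesssim\varepsilon^2$.

Let $C_*$ denote constants that may depend on $\|G\|_{C^{K+1}([0,t];L^\infty)}$ and $\varepsilon^{-1}\|N\|_{C^K([0,t];L^2)}$, but not on $n$. Put $y_0=\sum_{j<K}\|v^{(j)}\|_{1,F}^2$ and $y=\varepsilon^2+e+y_0$. From (7) and the inf-sup condition,

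$$
\sum_{j<K}\|p^{(j)}\|_{0,F}^2\le C_*y,\quad \|g_K\|_{0,F}^2\le C_*y_0,\quad \|g_K'\|_{0,F}^2\le C_*\mathcal D,\quad y_0'\le2\sqrt{y\mathcal D}.
$$

For large $C_*'$, the quantity $\tilde y=\varepsilon^2+e-(p^{(K-1)},g_K)+C_*'y_0$ is comparable to $y$. Summing (8) gives $\tilde y'+C^{-1}\mathcal D\le C_*\tilde y$. Gronwall's lemma and weak limits now give a solution with

$$
v\in W^{K-1,\infty}V\cap W^{K,\infty}L^2(\Omega)\cap H^KH^1(F),\qquad p\in W^{K-1,\infty}L^2(F).
$$

Near $t=0$, where $\bar v$ is the Taylor polynomial, we have $C_*\lesssim1$. Hence $e(t)\lesssim\varepsilon^2$ for almost every small $t$.

For this solution, (8) with $j<K$ follows by direct testing. The case $j=0$, applied to a difference, gives uniqueness.

For $j=K$, apply a time difference quotient $\delta_h$ to (7) with $j=K-1$, and test with $\delta_hv^{(K-1)}$. Integrate the pressure term by parts in time. Locally in time,

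$$
\delta_hp^{(K-2)}\to p^{(K-1)}\ \text{in }L^2L^2,\qquad B\delta_hv^{(K-1)}=\delta_hg_{K-1}-(\delta_hB)v^{(K-1)}(\cdot+h)\to g_K\ \text{in }H^1L^2 .
$$

The other difference quotients converge in $L^2$ in time. So (8) holds for $j=K$ in the sense of distributions.

**Step 3: coefficients.** Let $\Theta$ be any of the smooth functions of $G$ that occur as coefficients. We have $G^{(i)}=\nabla E\bar v^{(i-1)}$, and $H^2\subset L^\infty$ is an algebra. Hence

$$
\sum_{i=1}^{K-1}\|\Theta^{(i)}\|_{L^\infty H^2}+\sum_{i=1}^{K}\|\Theta^{(i)}\|_{L^2L^2\cap L^\infty L^2}+\|\Theta^{(K+1)}\|_{L^2L^2+L^1L^2}\lesssim\eta,\tag{9}
$$

$$
\sum_{j\le K-2}\|N^{(j)}\|_{L^\infty H^2}+\sum_{j<K}\|N^{(j)}\|_{L^2L^2\cap L^\infty L^2}+\|N^{(K)}\|_{L^2L^2+L^1L^2}\lesssim\eta^2\le\varepsilon .\tag{10}
$$

Indeed, since $2(K-1)>K$, each product contains at most one factor with $K-1$ or more time derivatives on $\bar v$. All its other factors are bounded.

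**Step 4: spatial regularity.** Let $Z^2=\varepsilon^2+\operatorname{ess\,sup}e+\int_0^T\mathcal D$, which is finite. Korn's inequality in $S$ and integration in time in $F$ give

$$
\|a\|_{1,S}+\sum_{j<K}\|v^{(j)}\|_V\lesssim Z .
$$

Then (5) and (7) give $\|p^{(j)}\|_{0,F}\lesssim Z$ for $j<K$.

For $j\le K-2$, the triple $(a^{(j)},v^{(j)}|_F,p^{(j)})$ solves the problem of Lemma 3 with $|h_0|_{5/2}\lesssim\varepsilon$ and

$$
\ell=-m(v^{(j+1)},\cdot)-R_j+(a^{(j)},\cdot)_S,\qquad g=g_j+\int_Fp^{(j)},\qquad f=-r^{(j+1)} .
$$

By (3), (9), (10) and induction on $j$, these data have norm $\lesssim Z$ for $l=2$. Existence for $l=2$ and uniqueness for $l=0$ give

$$
X_T\lesssim Z .
$$

For $\varphi\in H^1_0(F)^3$, the Piola identity gives $(1,B\varphi)_F=0$. With such test functions we may replace $p$ by $\pi$ in (7), and the solid terms vanish. Induction on $j$ yields

$$
\|\pi\|_{H^{K-1}L^2}\lesssim\|v\|_{H^KH^1}+\|N\|_{H^{K-1}L^2}\lesssim Z .\tag{11}
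$$

The mean pressure is merely bounded: $\|c\|_{W^{K-1,\infty}}\lesssim Z$.

**Step 5: closing the estimate.** Integrate (8) in time. By (10), the terms containing $N$ contribute $O(\varepsilon Z)$. We show that each remaining term contributes $O(\eta Z^2)$. Split $p=c+\pi$.

The terms from $m'$ and $R_j$ are products of three factors:

- $\Theta^{(i)}$, with $1\le i\le j$, or $\Theta'$;
- one of $v^{(j-i+1)}$, $\nabla v^{(j-i)}$, $\pi^{(j-i)}$, $c^{(j-i)}$;
- $v^{(j)}$ or $\nabla v^{(j)}$, which lies in $L^2L^2$.

If $i=K$, or if the second factor is $c^{(j-i)}$, then the second factor is bounded and the first lies in $L^2L^2$. Otherwise the first is bounded and the second lies in $L^2L^2$.

The terms $(p^{(j)},g_j)$ for $j<K$, and $(p^{(K-1)},g_K')$, consist of products $p^{(l)}\Theta^{(i)}\nabla v^{(s)}$ with $l<K$, $i\ge1$ and $i+s\le K+1$. The $L^1L^2$ part of $\Theta^{(K+1)}$ is paired with $p^{(K-1)}\in L^\infty L^2$ and the bounded function $\nabla v$. For the rest:

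- In a term with $c^{(l)}$, that factor is bounded and the other two lie in $L^2L^2$.
- In a term with $\pi^{(l)}$, use (11). Either $i<K$ and $\Theta^{(i)}$ is bounded, or $s\le1\le K-2$ and $\nabla v^{(s)}$ is bounded. The remaining factor lies in $L^2L^2$.

Finally, $|(p^{(K-1)},g_K)|\lesssim\eta Z^2$ at almost every time, by (9). Thus $Z^2\lesssim\varepsilon^2+\varepsilon Z+\sqrt\varepsilon Z^2$, and so $Z\lesssim\varepsilon$. ∎

## 4. The nonlinear problem

**Proposition 5.** *Fix a sufficiently small $\delta_1>0$. For any body and compatible data of sufficiently small size $\varepsilon$, problem (2) has a unique solution on an interval $[0,T_*)$, with $X_{T_*}\lesssim\varepsilon$ and $|r|\le\delta_1$. Either $T_*=\infty$, or $|r(t)|\to\delta_1$ as $t\to T_*$. Moreover $T_*\gtrsim\varepsilon^{-2}$.*

*Proof.* We use retarded mollification, as in [CKN]. Choose $\rho\in C_c^\infty(1,2)$ with integral one and vanishing moments of orders $1,\dots,K$. Put $\rho_\tau(t)=\tau^{-1}\rho(t/\tau)$ for $0<\tau<1$. Extend $v|_F$ to $t<0$ by $\sum_{j\le K-2}t^jv_j/j!$, and take $\bar v=\rho_\tau*v$.

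On $[0,\tau]$, the function $\bar v$ equals this polynomial, so Proposition 4 applies there. Suppose the solution has been constructed on $[0,l\tau]$, with $X_{l\tau}\le C_0\varepsilon$ and $|r|\le\delta_1$. Then $\bar v$ is known and smooth on $[0,(l+1)\tau]$. We have

$$
\bar v^{(j)}=\rho_\tau*v^{(j)}\quad(j<K),\qquad \bar v^{(K)}=\rho_\tau*(1_{t>0}v^{(K)})+\rho_\tau v_{K-1}.
$$

Hence $\eta\le C(1+C_0)\varepsilon\le\sqrt\varepsilon$. Extend $\xi|_\Gamma$ to $t<0$ by integrating $v$. Then $G=\rho_\tau*\nabla E\xi$, so

$$
\|G\|_{2,F}\le C\big(\delta_1+(1+C_0)\varepsilon\big)\le\delta_0 .
$$

Proposition 4 extends the solution to $[0,(l+1)\tau]$ with the same bound $C_0\varepsilon$.

This continues up to the first time $T_\tau\le\infty$ at which $|r|=\delta_1$. By (3), $|r(t)|\lesssim\varepsilon(1+\sqrt t)$, so $T_\tau\gtrsim\varepsilon^{-2}$.

Choose $\tau\to0$ along a sequence with $T_\tau\to T_*$. The velocities are bounded in $W^{1,\infty}H^3(F)$. Along a subsequence, $v$, $\bar v$, their gradients and $G$ converge uniformly on $[0,T]\times\overline F$ for each $T<T_*$, and $v$ and $\bar v$ have the same limit. Weak limits in the other terms give a solution of (2) with the stated bound. Since the functions $r$ are uniformly Lipschitz, the alternative at $T_*$ follows.

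For uniqueness, let $(\tilde\xi,\tilde v,\tilde p)$ be another solution. In this paragraph constants may depend on both solutions. Put $d=\xi-\tilde\xi$ and $u=v-\tilde v$. Differences of coefficients are $O(\|d\|_{1,S})$ in $L^2(F)$. Their time derivatives, and the difference of the terms $N$, are $O(\|d\|_{1,S}+\|u\|_{1,F})$ in $L^2(F)$. Set

$$
\zeta=\mathcal B(B\mathcal B)^{-1}(\tilde B-B)\tilde v,\qquad \varphi=u-\zeta .
$$

Then $B\varphi=0$. Because $\nabla\tilde v$ and $\nabla\tilde v'$ are bounded in $F$,

$$
\|\zeta\|_V\lesssim\|d\|_{1,S},\qquad \|\zeta'\|_V\lesssim\|d\|_{1,S}+\|u\|_{1,F}.
$$

Test the difference of the equations with $\varphi$. For $y=m(\varphi,\varphi)+k(d,d)+\|d\|_{0,S}^2$, this gives

$$
y'+C^{-1}\|u\|_{1,F}^2\le Cy+C\sqrt y\,\|u\|_{1,F}.
$$

Since $y(0)=0$, we get $y=0$. Then $p=\tilde p$ by (5). ∎

For an attached body $r=0$, so $T_*=\infty$. For any body, the solution satisfies (9)–(11) with $\bar v=v$ and $\eta,Z\lesssim\varepsilon$.

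## 5. A free body does not drift away

**Proposition 6.** *In case (B), $T_*=\infty$ and*

$$
\sup_t|r|+\|\alpha\|_{L^2H^{1/2}}+\big\||w|^2\big\|_{L^2}+\|cw\|_{L^2}\lesssim\varepsilon .
$$

*Moreover $w(t)\to0$ and $b(t)$ converges as $t\to\infty$.*

*Proof.* The bounds are immediate on $[0,2]$. Fix $2\le T<T_*$. We write $O_1(\delta)$ and $O_2(\delta)$ for functions whose norm in $L^1(0,T)$ or $L^2(0,T)$ is $\lesssim\delta$. Put

$$
z=cw,\qquad Y=\varepsilon+\big\||w|^2\big\|_{L^2(0,T)} .
$$

We will show that $Y+\|\alpha\|_{L^2H^{1/2}}\lesssim\varepsilon$. By continuity in $T$, we may assume that this quantity is at most one.

**Step 1: the equation in the solid.** Let $Wx=w\times x$, and let $\tilde a$ be the harmonic function in $S$ with the boundary values of $a$. Then $\|\tilde a\|_{1,S}\lesssim|\alpha|_{1/2}$, and $\|\tilde a^{(j)}\|_{3,S}\lesssim\varepsilon$ for $j<K$. The Piola identity on $\Omega$ gives, for $\varphi\in V$,

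$$
-(1,B\varphi)_F=\int_S\operatorname{Cof}(I+\nabla\xi):\nabla\varphi=\int_S\operatorname{Cof}(I+W+\nabla\tilde a):\nabla\varphi .\tag{12}
$$

Taking $\varphi=v$ shows that the volume is conserved. The volume depends only on boundary values, so $\int_S\det(I+W+\nabla\tilde a)=|S|$. We have

$$
\det(I+W)=1+|w|^2,\quad \operatorname{Cof}(I+W)=I+W+w\otimes w,\quad W:\nabla\varphi=w\cdot\operatorname{curl}\varphi .
$$

Also $\int_S\operatorname{curl}\tilde a=\int_S\operatorname{curl}a=0$. Expanding the determinant gives

$$
q:=\int_S\operatorname{div}a=-|S||w|^2+O\big(|w|^2|\alpha|_{1/2}+|\alpha|_{1/2}^2\big).\tag{13}
$$

In particular, $|w|^2\lesssim\varepsilon$ and $q=-|S||w|^2+O_2(\varepsilon)$.

Extend $\varphi\in H^1(S)^3$ by $E\varphi$ and insert it in (2). We obtain

$$
(a'',\varphi)_S+k(a,\varphi)+c\int_S\operatorname{div}\varphi+z\cdot\int_S\operatorname{curl}\varphi=f(\varphi),\tag{14}
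$$

where

$$
\begin{aligned}
f(\varphi)={}&-(r'',\varphi)_S-(Jv'+N,E\varphi)_F-\mathfrak a(v,E\varphi)+(\pi,BE\varphi)_F\\
&-c\int_S\big[\operatorname{Cof}(I+W+\nabla\tilde a)-I-W\big]:\nabla\varphi .
\end{aligned}
$$

The bracket is $O(|w|^2+|\nabla\tilde a|)$, so its $L^2L^2$ norm is $\lesssim1$. Its time derivatives of orders $1,\dots,K-1$ are $O(\varepsilon)$ in $L^2L^2$, by (3). Together with (9)–(11), this gives

$$
\|f\|_{H^{K-1}(0,T;H^1(S)')}\lesssim\varepsilon .
$$

Choose $\chi\in C_c^\infty(0,T)$ equal to one on $[1,T-1]$, with derivative bounds independent of $T$. For $g\in\{a,\alpha,c,z,q\}$, let $\hat g(\omega)$ be the Fourier transform in time of $\chi g$. Then

$$
-\omega^2(\hat a,\varphi)_S+k(\hat a,\varphi)+\hat c\int_S\operatorname{div}\varphi+\hat z\cdot\int_S\operatorname{curl}\varphi=\mathfrak f(\omega)(\varphi).\tag{15}
$$

The forms are extended bilinearly, and $\mathfrak f$ is the transform of $\chi f+(2\chi'a'+\chi''a,\cdot)_S$. Thus

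$$
\big\|\langle\omega\rangle^{K-1}\mathfrak f\big\|_{L^2}\lesssim\varepsilon,\qquad \big\|\omega\langle\omega\rangle^{K-1}|\hat\alpha|_{1/2}\big\|_{L^2}\lesssim\varepsilon,\tag{16}
$$

where the second bound follows from (3).

**Step 2: low frequencies.** Let $|\omega|\le1$. Taking $\varphi=x$ and $\varphi=\mathbf e\times x$, with $\mathbf e\in\mathbb R^3$, in (15) gives $|\hat c|+|\hat z|\lesssim\|\hat a\|_{1,S}+\|\mathfrak f\|$. Taking $\varphi=\overline{\hat a}$ gives

$$
\|\hat a\|_{1,S}^2\lesssim\omega^2\|\hat a\|_{1,S}^2+|\hat c||\hat q|+\|\mathfrak f\|\|\hat a\|_{1,S}.
$$

Hence, for a fixed small $\sigma>0$,

$$
\|\hat a\|_{1,S}+|\hat c|+|\hat z|\lesssim|\hat q|+\|\mathfrak f\|\qquad(|\omega|\le\sigma).\tag{17}
$$

The right side has $L^2$ norm $\lesssim Y$. With (16), we conclude that

$$
|\alpha|_{1/2}=O_2(Y).\tag{18}
$$

The choice $\varphi=x$ gives more precisely

$$
3|S|\hat c+3\beta\hat q=\omega^2(\hat a,x)_S+\mathfrak f(x).
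$$

Since $|\hat q|\lesssim|\hat\alpha|_{1/2}$, the right side is $O(\varepsilon)$ in $L^2(-\sigma,\sigma)$, by (16) and (17). Using (13), we obtain

$$
\big\|\mathcal F[\chi(c-\beta|w|^2)]\big\|_{L^2(-\sigma,\sigma)}\lesssim\varepsilon .\tag{19}
$$

**Step 3: high frequencies.** We prove that

$$
z=O_2(Y).\tag{20}
$$

This is the only step that uses (NR). For $\theta\in\mathbb S^2$, test (15) with the plane waves

$$
\theta\,e^{-i\omega\theta\cdot x/c_P}\qquad\text{and}\qquad \mathbf e\,e^{-i\omega\theta\cdot x/c_S},\quad \mathbf e\perp\theta,\ |\mathbf e|=1 .
$$

They solve $-\operatorname{div}\Sigma(\varphi)=\omega^2\varphi$, so the first two terms of (15) sum to $\int_\Gamma\hat\alpha\cdot\Sigma(\varphi)n$. The first wave is curl-free and the second is divergence-free. Dividing by $|\omega|\ge\sigma$ gives

$$
|\hat c|\,|\widehat{1_S}(\omega\theta/c_P)|+|\theta\times\hat z|\,|\widehat{1_S}(\omega\theta/c_S)|\lesssim|\hat\alpha|_{1/2}+\|\mathfrak f\| .\tag{21}
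$$

Define $\mathcal A_\theta g(t)=\int_Sg(t-\theta\cdot x/c_P)\,dx$. Its symbol is $\widehat{1_S}(\omega\theta/c_P)$. By (16), (17) and (21),

$$
\|\mathcal A_\theta(\chi c)\|_{H^{K-1}(\mathbb R)}\lesssim Y
$$

uniformly in $\theta$.

Extend $w$ from $[0,T]$ to $\mathbb R$ with $|w|\lesssim1$ and $\|w'\|_{H^K(\mathbb R)}\lesssim\varepsilon$. Then $\|w(\cdot-s)-w\|_{H^{K-1}}\lesssim|s|\varepsilon$. Since $\|\chi c\|_{W^{K-1,\infty}}\lesssim\varepsilon$,

$$
\|\mathcal A_\theta(\chi z)-w\,\mathcal A_\theta(\chi c)\|_{H^{K-1}}\lesssim\varepsilon^2 .
$$

Therefore $\|\mathcal A_\theta(\chi z)\|_{H^{K-1}}\lesssim Y$.

For a real unit vector $\mathbf e$, the set $\{|\theta\times\mathbf e|\le\delta\}$ has area $O(\delta^2)$, and $\widehat{1_S}$ is bounded. Taking $\delta$ to be a small multiple of $\Psi(\kappa)$ gives

$$
\int_{\mathbb S^2}|\theta\times\mathbf e|^2|\widehat{1_S}(\kappa\theta)|^2d\theta\ge\delta^2\big(\Psi(\kappa)^2-C\delta^2\big)\gtrsim\Psi(\kappa)^4 .
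$$

Apply this to the real and imaginary parts of $\hat z$. Square (21) and the bound for $\mathcal A_\theta(\chi z)$, and integrate in $\theta$. The result is

$$
\int_{|\omega|\ge\sigma}\langle\omega\rangle^{2K-2}\big[\Psi(\omega/c_P)^2+\Psi(\omega/c_S)^4\big]|\hat z|^2\,d\omega\lesssim Y^2 .
$$

The function $\Psi$ is even and bounded. By (NR) and $K-1\ge2\gamma$, the weight is bounded below. With (17), this proves (20).

**Step 4: two consequences.** Let $\varphi$ be a fixed infinitesimal rigid motion. Then (15) gives $\omega^2|(\hat a,\varphi)_S|\lesssim|\hat z|+\|\mathfrak f\|$. Using this for $|\omega|\ge\sigma$ and (17) otherwise, we find $(a',\varphi)_S=O_2(Y)$. Hence

$$
(v,\varphi)_S=O_2(Y).\tag{22}
$$

Next, choose an even real $\zeta\in C_c^\infty(-\sigma,\sigma)$ equal to one near zero. Let $\varrho$ have Fourier transform $(1-\zeta)/(i\omega)$. It is the Heaviside function minus a primitive of a Schwartz function of integral one. So it is bounded and rapidly decreasing.

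Put $c_1=\varrho*(\chi c)$. Then $|c_1|\lesssim\varepsilon$. The commutator estimate of Step 3, now in $L^2$, gives

$$
c_1w=\varrho*(\chi z)+O_2(\varepsilon^2)=O_2(Y).
$$

With $\zeta(D_t)$ denoting the Fourier multiplier, we have

$$
\chi(c-\beta|w|^2)=c_1'-\beta\,\varrho*(\chi|w|^2)'+\zeta(D_t)\big[\chi(c-\beta|w|^2)\big].
$$

By (3) and (19), it follows that $c=\beta|w|^2+c_1'+O_2(\varepsilon)$. Let $Q=Q(r)[w,w]$ be any quadratic form in $w$ whose coefficients are smooth in $r$. Since $|Q'|\lesssim|w||r'|$, we obtain

$$
cQ=\beta|w|^2Q+(c_1Q)'+O_1(\varepsilon Y).\tag{23}
$$

**Step 5: an equation for $r$.** We test with the Stokes flows generated by rigid motions, as in the Lorentz reciprocal theorem.

For $|r|\le\delta_1$, let $\mathfrak a_r$ and $B_r$ correspond to $G=\nabla Er$. For an infinitesimal rigid motion $\varphi$, define $(\psi,\varpi)\in V\times L^2_0(F)$ by

$$
\psi=\varphi\ \text{in }S,\qquad B_r\psi\ \text{is constant in }F,\qquad \mathfrak a_r(\psi,\phi)=(\varpi,B_r\phi)_F\quad(\phi\in H^1_0(F)^3).
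$$

This is a small perturbation of the Dirichlet Stokes problem. Its solution, written $\psi=\psi_r\varphi$, depends smoothly on $r$ in $H^3(F)\times H^2(F)$. In particular, $\nabla\psi$ and $\varpi$ are bounded.

For $\phi\in V$, the expression $\mathfrak a_r(\psi,\phi)-(\varpi,B_r\phi)_F$ depends only on $\phi|_\Gamma$. Write it as $\mathcal T(r)(\phi|_\Gamma)\cdot\varphi$, where $\mathcal T(r):H^{1/2}(\Gamma)^3\to\mathbb R^6$. Let $A(r)$ be the restriction of $\mathcal T(r)$ to rigid motions. Then

$$
A(r)\varphi_1\cdot\varphi_2=\mathfrak a_r(\psi_r\varphi_1,\psi_r\varphi_2),
$$

so $A(r)$ is symmetric and uniformly positive definite.

Test (2) with $\psi=\psi_{r(t)}\varphi$, and define $\mathcal P\cdot\varphi=m(v,\psi)$. By (22), $\mathcal P=O_2(Y)$. Note that $\psi'=0$ in $S$, that $k(\xi,\psi)=0$, and that $\|G-\nabla Er\|_{0,F}\lesssim|\alpha|_{1/2}$. Using also $Bv=0$ and $\int_F\pi=0$, we get

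$$
\begin{aligned}
m(v',\psi)+(N,\psi)_F&=\mathcal P'\cdot\varphi+O(\|v\|_{1,F}^2),\\
\mathfrak a(v,\psi)&=\big(A(r)r'+\mathcal T(r)\alpha'\big)\cdot\varphi+O(|\alpha|_{1/2}\|v\|_{1,F}),\\
(\pi,B\psi)_F&=O(|\alpha|_{1/2}\|\pi\|_{0,F}).
\end{aligned}
$$

For the mean pressure, use (12) with $\varphi=b_\varphi+w_\varphi\times x$. Here $\nabla\varphi$ is a constant skew matrix, and $\int_S\operatorname{curl}\tilde a=0$. So the terms that are linear in $\nabla\tilde a$ and independent of $w$ vanish, and

$$
-c\,(1,B\psi)_F=2|S|\,z\cdot w_\varphi+O\big(|z||\alpha|_{1/2}+|\alpha|_{1/2}^2\big).
$$

By (11), (18) and (20), all these errors are $O_1(Y^2)$.

Set $y=(y_b,y_w)=A(r)^{-1}(\mathcal P+\mathcal T(r)\alpha)$. Then $y=O_2(Y)$ and $|y|+|y'|\lesssim\varepsilon$. Since $r'=O_2(\varepsilon)$, we arrive at

$$
(r+y)'=-c\,M(r)w+O_1(Y^2),\qquad M(r)w=2|S|A(r)^{-1}(0,w).\tag{24}
$$

Let $M_b$ and $M_w$ be the translational and rotational blocks of $M$. The matrix $M_w$ is symmetric and uniformly positive definite.

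**Step 6: integration.** Multiply the rotational part of (24) by $M_w^{-1}w$, and use (23) with $Q=|w|^2$. Since $|w|\lesssim\sqrt\varepsilon$,

$$
\Big(\tfrac12w\cdot M_w^{-1}w+y_w\cdot M_w^{-1}w+c_1|w|^2\Big)'+\beta|w|^4=O_1\big(\varepsilon Y+\sqrt\varepsilon\,Y^2\big).
$$

Integration gives $\sup|w|^2+Y^2\lesssim\varepsilon^2+\varepsilon Y+\sqrt\varepsilon\,Y^2$. Hence $Y+\sup|w|\lesssim\varepsilon$. With (18), this closes the continuity argument.

For the translation, let $H=M_bM_w^{-1}$, and let $dH$ be its differential in $r$. Eliminating $cw$ from (24) gives

$$
\big(b+y_b-H(w+y_w)\big)'=-dH[r']w+O_1(\varepsilon^2).
$$

Substitute $r'$ from (24) and apply (23) componentwise:

$$
\begin{aligned}
-dH[r']w&=dH[y']w+c\,dH[Mw]w+O_1(\varepsilon^2)\\
&=\big(dH[y]w+c_1\,dH[Mw]w\big)'+O_1(\varepsilon^2).
\end{aligned}
$$

Thus, on $[0,T]$, the function $b$ differs by $O(|w|+|y|)$ from a function of total variation $O(\varepsilon^2)$. Consequently $|r|\lesssim\varepsilon$, and Proposition 5 gives $T_*=\infty$.

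All bounds are uniform in $T$. The functions $|w|^2$ and $y$ are Lipschitz and square integrable, so they tend to zero. If $b$ did not converge, it would make infinitely many oscillations of a fixed size at late times. This would contradict the uniform bound on the variation. ∎

## 6. Long-time behaviour

We complete the proof of Theorem 1. The fluid velocity lies in $H^1(0,\infty;H^1(F))\cap L^\infty H^3(F)$. By interpolation, $\|v(t)\|_{2,F}\to0$.

Assume that the body has natural volume. In case (A), the derivation of (13)–(18) applies with $r=0$ and $z=0$. One uses test functions that vanish on $\Gamma_S$, and replaces $x$ by any such function with $\int_S\operatorname{div}\varphi\ne0$. In both cases, therefore, $\alpha$, $z$ and $f$ are square integrable on $(0,\infty)$.

By (8), $e_0'=O(\|v\|_{1,F}^2)$. So $e_0(t)$ has a limit $\mathcal E$.

**Limit trajectories.** Let $t_n\to\infty$. By the bound on $X_\infty$, a subsequence of $(a,a',c)(t_n+\cdot)$ converges locally uniformly in $H^1(S)\times L^2(S)\times\mathbb R$. Call the limit $(a_\infty,a_\infty',c_\infty)$. Then $a_\infty$ vanishes on $\partial S$ and has energy $\mathcal E$. By (14),

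$$
(a_\infty'',\varphi)_S+k(a_\infty,\varphi)+c_\infty\int_S\operatorname{div}\varphi=0\tag{25}
$$

for all $\varphi\in H^1(S)^3$ that vanish on $\Gamma_S$.

Expand $a_\infty=\sum_\omega(\phi_\omega\cos\omega t+\tilde\phi_\omega\sin\omega t)$ over the distinct Dirichlet eigenfrequencies. Take $\varphi$ with $\int_S\operatorname{div}\varphi=0$, multiply (25) by $\cos\omega t$, and average over $(0,t)$ as $t\to\infty$. This gives $k(\phi_\omega,\varphi)=\omega^2(\phi_\omega,\varphi)_S$. Hence $\phi_\omega$ is zero or a pressure mode, and the same holds for $\tilde\phi_\omega$. So $a_\infty$ is a pressure wave. If $c_\infty=0$ on $(0,\infty)$, the argument applies to every $\varphi$, and all these modes have $s=0$.

A free body has no mode with $s=0$. Indeed, the extension by zero of such a mode would be an $L^2$ eigenfunction of the Lamé operator on $\mathbb R^3$, with Fourier transform supported on two spheres. Testing a mode with the longitudinal plane waves gives $s\,\Psi(\omega/c_P)=0$. So a free body has no pressure modes at all if $\Psi$ has no zeros.

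If $\mathcal E=0$, then (4) holds with $\xi_*=0$. Assume from now on that $\mathcal E>0$.

**Integrability of $q$.** In case (A), (13) gives $q\in L^1(0,\infty)$ directly.

In case (B), there are $l,\delta>0$ such that $\int_t^{t+l}c^2\ge\delta$ for all large $t$. Otherwise we could find $t_n\to\infty$ with $\int_{t_n}^{t_n+n}c^2\to0$. The resulting limit would have $c_\infty=0$ on $(0,\infty)$, and hence $a_\infty=0$. This contradicts $\mathcal E>0$.

On each late interval $I$ of length $l$, we have $|w(t)|^2\le2|w(t')|^2+2l\int_I|w'|^2$ for $t,t'\in I$. Averaging in $t'$ with weight $c(t')^2$ gives

$$
\sup_I|w|^2\le\frac2\delta\int_I|z|^2+2l\int_I|w'|^2 .
$$

Thus $w\in L^2(0,\infty)$, and (13) again gives $q\in L^1(0,\infty)$.

**Convergence to one wave.** Choose an $L^2$-orthonormal basis $(\phi_j)$ of the closed span of the pressure modes, consisting of modes. Let $\omega_j$ and $s_j$ be their constants, and put $a_j=(a,\phi_j)_S$. For a free body, Green's formula shows that $\phi_j$ is orthogonal to rigid motions. In both cases, testing (2) with $\phi_j$ extended by zero gives

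$$
a_j''+\omega_j^2a_j=-s_jq .
$$

Since $q\in L^1$, there is a free oscillation $a_j^*$ such that $a_j-a_j^*$ and its derivative tend to zero.

Consider any convergent sequence of translates as above. The $j$-th coefficient of $a_\infty$ is the limit of $a_j^*(t_n+\cdot)$, so it has the same energy as $a_j^*$. These energies sum to $\mathcal E$. Hence $\xi_*=\sum_ja_j^*\phi_j$ is a pressure wave, and the tails of this series are small uniformly in time.

It follows that $(\xi_*,\xi_*')(t_n)$ and $(a,a')(t_n)$ have the same limit in $H^1\times L^2$. Every sequence $t_n\to\infty$ has such a subsequence. Together with the convergence of $r$, this proves (4). ∎

## 7. Proof of Proposition 2

By Sard's theorem, for almost every $\theta$ both $\pm\theta$ are regular values of the Gauss map of $\Gamma$. Then $x\mapsto\theta\cdot x$ has finitely many critical points $x_l(\theta)$ on $\Gamma$, all nondegenerate. Apply stationary phase to

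$$
\widehat{1_S}(\kappa\theta)=\frac i\kappa\int_\Gamma(\theta\cdot n)e^{-i\kappa\theta\cdot x}.
$$

This gives

$$
\kappa^2\,\widehat{1_S}(\kappa\theta)=\sum_lA_l(\theta)e^{-i\kappa\theta\cdot x_l(\theta)}+O(|\kappa|^{-1}),\qquad A_l(\theta)\ne0.\tag{26}
$$

The functions $A_l$ and $x_l$ are smooth near such a direction. The expansion is locally uniform in $\theta$, as $\operatorname{Re}\kappa\to+\infty$ with $\operatorname{Im}\kappa$ bounded.

**Part 1.** Fix such a $\theta$ for which $\theta\cdot x$ has a unique maximum point on $\Gamma$. This is possible because the support function is differentiable almost everywhere. The sum in (26) is then a nonzero exponential polynomial in $\kappa$.

Put $g(\kappa)=(\kappa+4)^2\,\widehat{1_S}(\kappa\theta)$. The translates $g(j+\cdot)$, for $j=0,1,2,\dots$, form a normal family on the disc of radius $3$. By (26), zero is not in its closure. By compactness and Hurwitz's theorem, each translate has at most $d$ zeros in the closed disc of radius $2$, for some $d$ independent of $j$. After division by these zeros, the translates are uniformly bounded below on the unit disc.

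Let $\mathcal Z$ be the set of the corresponding zeros of $g$. It has boundedly many points in each vertical strip of width one, and $0\notin\mathcal Z$. We have shown that

$$
|g(\kappa)|\gtrsim\min\big(1,\operatorname{dist}(\kappa,\mathcal Z)\big)^d\qquad(\kappa\ge0).\tag{27}
$$

Fix $\vartheta_0>1$ and $0<\delta<1$. Consider the $\vartheta\in[1,\vartheta_0]$ for which $|z_2-\vartheta z_1|<\delta|z_1|^{-2}$ for some $z_1,z_2\in\mathcal Z$. For each $z_1$, only $O(|z_1|)$ points $z_2$ matter, and each excludes a set of length at most $2\delta|z_1|^{-3}$. The total excluded measure is $\lesssim\delta\sum_{z_1}|z_1|^{-2}\lesssim\delta$.

So almost every $\vartheta$ avoids the excluded set for some $\delta>0$. For such $\vartheta$, the triangle inequality gives

$$
\operatorname{dist}(\kappa,\mathcal Z)+\operatorname{dist}(\vartheta\kappa,\mathcal Z)\gtrsim(1+\kappa)^{-2}.
$$

Finally, $\widehat{1_S}(\kappa\,\cdot)$ has Lipschitz constant $O(\kappa)$ on the sphere. Therefore $\Psi(\kappa)\gtrsim|\widehat{1_S}(\kappa\theta)|^2/(1+\kappa)$. With (27), this proves (NR) with $\gamma=4d+5$.

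**Part 2.** Let the given line be normal to $\Gamma$ at $x_0$. By compactness and transversality, the normal lines at nearby points are also normal at only one point. The Gauss map is a local diffeomorphism at $x_0$. So there is a small cap $U\subset\mathbb S^2$ on which (26) holds, with a branch $x_1(\theta)$ such that $x_1-x_l$ is never parallel to $\theta$ for $l\ne1$.

The spherical gradient of $\theta\cdot(x_1(\theta)-x_l(\theta))$ is the component of $x_1-x_l$ orthogonal to $\theta$. Hence it does not vanish on $U$.

Multiply (26) by $\chi(\theta)\overline{A_1(\theta)}e^{i\kappa\theta\cdot x_1(\theta)}$, where $\chi\in C_c^\infty(U)$ is nonnegative and nonzero, and integrate over $U$. The terms with $l\ne1$ tend to zero by nonstationary phase. The term $l=1$ is a positive constant. By the Cauchy–Schwarz inequality, $\Psi(\kappa)\gtrsim\kappa^{-2}$ for large $\kappa$.

The analytic function $\Psi^2$ therefore has finitely many positive zeros, and $\Psi(0)>0$. So (NR) holds with $\gamma=2$ unless $\vartheta$ is a quotient of two of these zeros. ∎
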